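# Arbitrarily many steady states of equal mass for the hard-sphere Boltzmann equation with a non-isothermal diffuse wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we show that the steady state of a hard-sphere gas in a closed container is not determined by the wall temperature and the total mass. For every smooth uniformly convex domain in $\mathbb R^3$ and every $k$, we construct a smooth positive wall temperature and an open interval of masses for which the stationary Boltzmann equation with diffuse reflection has at least $k$ bounded solutions with Gaussian tails. The wall is at rest and there is no external force. The solutions are fixed points of an operator parametrized by the mean particle flux at the wall. Two-sided bounds show that their mass oscillates as this flux increases.

## 1. Introduction

Describing the states that a gas can maintain out of thermal equilibrium is a basic problem of kinetic theory. If the wall of the container has constant temperature, the $H$-theorem singles out one Maxwellian for each value of the mass. If the temperature varies along the wall, heat flows through the gas and no such selection principle is available. It is then natural to ask whether the wall temperature and the mass still determine the steady state.

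In this paper, we answer this question in the negative. Let $\Omega\subset\mathbb R^3$ be a bounded convex domain whose boundary is smooth and has positive principal curvatures, and let $n$ be the outward normal. Given a wall temperature $T:\partial\Omega\to(0,\infty)$ and a mass $m>0$, we consider

$$
\begin{cases}
v\cdot\nabla_xF=Q^+(F,F)-F\,\nu[F], & (x,v)\in\Omega\times\mathbb R^3,\\
F(y,v)=M_{T(y)}(v)\,J[F](y), & y\in\partial\Omega,\ v\cdot n(y)<0,\\
\iint F\,dv\,dx=m.
\end{cases}\tag{1.1}
$$

The wall Maxwellian and the outgoing flux are

$$
M_T(v):=\frac{e^{-|v|^2/2T}}{2\pi T^2},\qquad J[F](y):=\int_{v\cdot n>0}F(y,v)\,v\cdot n\,dv .
$$

The collisions are those of hard spheres:

$$
Q^+(f,g)(v):=\frac1{4\pi}\iint_{\mathbb R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,dv_*\,d\sigma,\qquad \nu[f](v):=\int|v-v_*|f(v_*)\,dv_*,
$$

where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. A *solution* of (1.1) is a function with $0\le F\le Ce^{-|v|^2/4}$ for some $C$, which is absolutely continuous along almost every chord and satisfies (1.1) almost everywhere.

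Our main result is Theorem 5.1. **For every such $\Omega$ and every $k$, there are a smooth positive $T$ and an open interval of masses $m$ for which (1.1) has at least $k$ solutions.**

The uniqueness theory of (1.1) is perturbative. Following early work of Guiraud [13], Esposito, Guo, Kim and Marra [10] constructed a locally unique, exponentially stable steady state when $T$ is close to a constant. Further results in this regime treat soft potentials [9], regularity [7], and Maxwell boundary conditions at large and small Knudsen number [15, 16]. For large temperature differences, existence is known in a slab, by Arkeryd and Nouri [2] for the Boltzmann equation and by Evans and Menegaki [11] for the BGK model. The lack of information on uniqueness or non-uniqueness is pointed out by Carlen, Esposito, Lebowitz, Marra and Mouhot [5], who study the question for a simplified model.

Multiple steady states are known when the gas is driven by gravity [1] or by prescribed inflow between rotating cylinders [3]. The recent non-uniqueness result [17] concerns renormalized solutions of the initial value problem. We know of no earlier example of non-uniqueness for (1.1).

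Our wall has temperature $1$, except on many tiny and very cold spots which fill a fraction $\epsilon$ of a small cap. Let $\mu$ be the mean particle flux at the wall. The construction rests on three observations.

First, the slow particles emitted by the spots carry almost all of the mass. They are produced at a rate proportional to $\mu$, and each is struck by a fast particle after a time proportional to $1/\mu$. The mass is therefore independent of $\mu$ to leading order.

Second, each of these collisions turns one fast particle into two. The layer of slow particles thus raises the collision frequency inside itself. Paths nearly parallel to a thin layer produce a logarithm, as is familiar in nearly free-molecular flow [6], and the relative increase is of order $\epsilon\log(\text{width}/\text{thickness})$. The thickness is proportional to $1/\mu$, so the mass *decreases* as $\mu$ grows.

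Third, further families of spots with other temperatures add mass at prescribed values of $\mu$. Alternating the two effects makes the mass cross one level many times.

In Section 2, we define the wall temperature and a fixed-point operator. In Section 3, we construct fixed points. In Section 4, we bound their mass from above and below, and in Section 5 we deduce the main theorem. Three auxiliary arguments are given in the appendices.

## 2. Fixed-point operator for the stationary problem

Throughout, the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\Omega$. We write

$$
M:=M_1,\qquad w(v):=e^{|v|^2/4},\qquad \hat v:=v/|v|,\qquad \Phi[f]:=\int|v|f\,dv,
$$

and denote the mean over $\partial\Omega$ by $\langle\cdot\rangle$. Note that $\int_0^\infty M_T(r\omega)r^3dr=1/\pi$ for every $T$ and every $\omega\in\mathbb S^2$.

### 2.1 Geometry of the container

Let $d(x):=\operatorname{dist}(x,\partial\Omega)$. For $x\in\overline\Omega$ and $\omega\in\mathbb S^2$, put

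$$
s(x,\omega):=\max\{t\ge0:x-t\omega\in\overline\Omega\},\qquad y_b(x,\omega):=x-s\omega .
$$

When a velocity is present, these are evaluated at $\omega=\hat v$. Where $s>0$, we have

$$
d\omega=\frac{(y_b-x)\cdot n(y_b)}{|y_b-x|^3}\,dS(y_b).\tag{2.1}
$$

Uniform convexity gives $(y-y')\cdot n(y)\asymp|y-y'|^2$ for $y,y'\in\partial\Omega$. We use two consequences.

First, consider a chord with endpoints $y,y'$, direction $\omega$ and length $L$. If $x$ is its point at distance $t$ from $y$, then

$$
L\asymp|\omega\cdot n(y)|,\qquad d(x)\gtrsim t(L-t).\tag{2.2}
$$

Indeed, if $z$ is a boundary point nearest to $x$, then

$$
d(x)=(z-x)\cdot n(z)\gtrsim\tfrac{L-t}{L}|z-y|^2+\tfrac tL|z-y'|^2\ge t(L-t).
$$

In particular, the part of any chord lying in $\{d<r\}$ has length $O(\sqrt r)$.

Second, define

$$
P\phi(y):=\frac1\pi\int_{\omega\cdot n(y)>0}\phi(y_b)\,\omega\cdot n(y)\,d\omega .
$$

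Then $P1=1$. By (2.1), the kernel of $P$ on $\partial\Omega$ lies between two positive constants. Subtracting the lower one, we find $q<1$ such that

$$
\|P\psi\|_\infty\le q\|\psi\|_\infty\quad\text{whenever }\langle\psi\rangle=0.\tag{2.3}
$$

### 2.2 Norms and a bilinear estimate

The operator $Q^+$ is symmetric, and conservation of energy gives $wQ^+(f,g)\le Q^+(wf,wg)$ for $f,g\ge0$. Its weak form is

$$
\int Q^+(f,g)\,\psi\,dv=\iint f(u)g(u_*)\,|u-u_*|\,\psi_{u,u_*}\,du\,du_*,\tag{2.4}
$$

where $\psi_{u,u_*}$ is the mean of $\psi$ over the sphere with diameter $[u,u_*]$. Let $\mathcal Rg(\omega,p)$ be the integral of $g$ over the plane $\{v:v\cdot\omega=p\}$. Carleman's representation [4] reads

$$
Q^+(f,g)(v)=\frac1\pi\int\frac{f(u)}{|v-u|}\,\mathcal Rg(\omega,v\cdot\omega)\,du,\qquad\omega=\frac{v-u}{|v-u|}.\tag{2.5}
$$

For $U=U(x,v)$ and $\alpha>0$, define

$$
\mathcal TU(x,v):=\frac1{|v|}\int_0^sU(x-t\hat v,v)\,dt,\qquad \|U\|_\alpha:=\int(\alpha+|v|)\sup_x|U(x,v)|\,dv .
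$$

Suprema in $x$ are essential suprema. For functions that are continuous along almost every chord, they also bound the traces.

For $U\ge0$, let $[U]_\alpha$ be the infimum of $\int_{\mathbb R}(\alpha+|p|)R(p)\,dp$ over all measurable $R$ such that

$$
\int_\gamma\mathcal RU(x,\omega,p)\,dl(x)\le R(p)\quad\text{for all chords }\gamma,\text{ all }\omega\text{ and all }p\neq0.
$$

This quantity can be small when $U$ is large on a sparse set of rays.

**Lemma 2.1.** *For $f,U\ge0$ and $\alpha>0$,*

$$
\|\mathcal TQ^+(f,U)\|_\alpha\lesssim\alpha^{-1}\|f\|_\alpha\min\{\|U\|_\alpha,[U]_\alpha\}.
$$

*Proof.* We may replace $f$ by $\sup_xf$. For the first bound we do the same with $U$. By Newton's theorem, the mean of $1/|v|$ over a sphere of diameter $|u-u_*|$ is at most $2/|u-u_*|$. Hence (2.4) gives

$$
\int\frac{\alpha+|v|}{|v|}Q^+(f,U)\,dv\le\iint f(u)U(u_*)(2\alpha+|u|+|u_*|)\,du\,du_*\le\frac2\alpha\|f\|_\alpha\|U\|_\alpha .
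$$

For the second bound, integrate (2.5) along the chord and write $v=u+t\omega$ and $p=v\cdot\omega=u\cdot\omega+t$. This gives

$$
\|\mathcal TQ^+(f,U)\|_\alpha\le\frac1\pi\int f(u)\int_{\mathbb S^2}\int_0^\infty\Big(\frac{\alpha t}{|v|}+t\Big)R(p)\,dt\,d\omega\,du .
$$

Now $t\le|p|+|u|$ and $|v|\ge\max\{|p|,|u\times\omega|\}$. Thus $t/|v|\le1+|\hat u\times\omega|^{-1}$, which is integrable on $\mathbb S^2$. The inner double integral is therefore $O(\int(\alpha+|u|+|p|)R\,dp)$, and the claim follows. ∎

### 2.3 The wall temperature

Fix $y_0\in\partial\Omega$, an integer $k\ge1$, and numbers $\Lambda,b_1,\dots,b_k,\theta_1,\dots,\theta_k\ge1$. These *data* are chosen in Section 5. For small $\delta>0$, set

$$
\epsilon:=\delta^3,\qquad D:=\delta^2,\qquad a:=\delta^{14},\qquad\Gamma:=\partial\Omega\cap B(y_0,D).
$$

The area fractions and thermal speeds of the cold spots are

$$
\epsilon_0:=\epsilon,\quad a_0:=a,\qquad\epsilon_j:=b_j\epsilon^2,\quad a_j:=\theta_j\delta^{12}\quad(1\le j\le k).
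$$

For small $\delta$ we have $\sum_j\epsilon_j\le2\epsilon$, $a\le a_j<1$ and $|\Gamma|\asymp D^2$.

Given $N\in\mathbb N$, divide $\Gamma$, up to a null set, into finitely many open cells of diameter at most $1/N$. In each cell, choose disjoint compact sets with area fractions $\epsilon_0,\dots,\epsilon_k$. Let $Z_j$ be the union of the sets with index $j$. Choose $T\in C^\infty(\partial\Omega)$ such that

$$
a^2\le T\le1,\qquad T=a_j^2\ \text{on }Z_j,\qquad Z:=\{T<1\}\subset\Gamma,\qquad\Big|Z\setminus\bigcup_jZ_j\Big|\le\frac1N .
$$

As $N\to\infty$, we have $1_{Z_j}\to\epsilon_j1_\Gamma$ weakly-$*$ in $L^\infty(\partial\Omega)$. We write

$$
\chi:=1_Z(y_b),\qquad E:=\chi\,M_{T(y_b)}(v),\qquad\bar E:=1_\Gamma(y_b)\sum_{j=0}^k\epsilon_jM_{a_j^2}(v).
$$

**Remark 2.2 (Order of the parameters).** The statements in Sections 3 and 4 hold for $\delta$ small depending on the data, and then $N$ large depending on $\delta$. The letter $K$ denotes constants that depend on $\Omega$ and the data, but not on $\delta$ or $N$. For example, $K\epsilon\delta\le\epsilon$.

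The symbol $o(1)$ denotes a quantity which, for fixed $\delta$, is uniformly bounded and tends to zero as $N\to\infty$. The convergence is locally uniform in $x\in\Omega$, and uniform over the solutions considered. By (2.2), the integral of such a quantity over a chord tends to zero uniformly in the chord.

### 2.4 Definition of the operator

For $\lambda\in[0,\Lambda]$, put $\mu:=\lambda\delta^{12}$ and $\mu_*:=\Lambda\delta^{12}$. Then

$$
\mu/a=\lambda/D,\qquad\mu/a_j=\lambda/\theta_j\quad(j\ge1).\tag{2.6}
$$

We look for $F=\mu f$ with $f=g+h$, where the wall flux $\phi$ of $f$ has mean $1$. The function $g$ describes the particles which were emitted from $Z$ and have since collided only with one another.

Given $(\phi,g,h)$, let

$$
A(x,v;t):=\frac\mu{|v|}\int_0^t\nu[f](x-t'\hat v,v)\,dt',\qquad A:=A(x,v;s).
$$

Let $\mathcal T_f$ be the operator $\mathcal T$ with the factor $e^{-A(x,v;t)}$ inserted in the integral. We define $\Psi_\lambda(\phi,g,h):=(\phi',g',h')$ by

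$$
\begin{aligned}
g'&:=\phi(y_b)\,E\,e^{-A}+\mu\,\mathcal T_fQ^+(g,g),\\
h'&:=\phi(y_b)(1-\chi)M\,e^{-A}+\mu\,\mathcal T_fQ^+(2g+h,h),\\
\phi'&:=1+J[g'+h']-\langle J[g'+h']\rangle .
\end{aligned}\tag{2.7}
$$

## 3. Construction of solutions

### 3.1 An invariant set

Put $\mathcal E:=2wE$ and $\mathcal M:=2wM$.

**Lemma 3.1.** *We have*

$$
\mu_*[\mathcal E]_1\le\frac{\mu_*}a[\mathcal E]_a\le K\epsilon,\qquad
\mu_*\|\mathcal TQ^+(\mathcal E,\mathcal E)\|_a+\mu_*\|\mathcal TQ^+(\mathcal E,\chi M)\|_1\le K\epsilon^2 .
$$

*Proof.* The first inequality holds because $a\le1$. Since $M_T\le a^{-4}M$,

$$
E\le\sum_j1_{Z_j}(y_b)M_{a_j^2}+a^{-4}1_{Z\setminus\bigcup Z_j}(y_b)M .
$$

By Lemma A.1, it suffices to prove the remaining bounds with $E$ replaced by $\bar E$ and $\chi$ by $2\epsilon$.

The solid angle of $\Gamma$ seen from $x$ is $O(\zeta(x))$, where

$$
\zeta(x):=\min\{1,D^2|x-y_0|^{-2}\}.
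$$

Let $U_j:=1_\Gamma(y_b)\,wM_{a_j^2}$, so that $U_j\le a_j^{-4}e^{-|v|^2/4a_j^2}$. Parametrize the plane $v\cdot\omega=p$ by $v=r\sigma$ with $\sigma\in\mathbb S^2$. Its area element is $r^3|p|^{-1}d\sigma$, and $r\ge|p|$. Estimating the integral both directly and in this parametrization gives

$$
\mathcal RU_j(x,\omega,p)\lesssim a_j^{-2}e^{-p^2/8a_j^2}\min\{1,a_j\zeta(x)/|p|\}.
$$

The last factor has integral $O(D\sqrt{a_j/|p|})$ over any line. As $a\le a_j$, we obtain $[U_j]_a\lesssim D$. Also $\|U_j\|_a\lesssim1$. Hence $[w\bar E]_a\lesssim\epsilon D$ and $\|w\bar E\|_a\lesssim\epsilon$. The claims follow from Lemma 2.1 and $\mu_*D/a=\Lambda$. ∎

As in the near-vacuum theory [14], we obtain majorants by dropping the loss term. Starting from $G=H=0$, iterate the monotone map on functions of $v$ given by

$$
\begin{aligned}
G'&:=\sup_x\mu_*\mathcal TQ^+(\mathcal E+G,\ \mathcal E+G),\\
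H'&:=\sup_x\mu_*\mathcal TQ^+(2\mathcal E+2G+\mathcal M+H,\ \mathcal M+H).
\end{aligned}\tag{3.1}
$$

**The bound $G$.** Lemmas 2.1 and 3.1 give

$$
\|G'\|_a\le K(\epsilon^2+\epsilon\|G\|_a+D^{-1}\|G\|_a^2).
$$

Since $\epsilon^2/D=\epsilon\delta$ is small, the inequality $\|G\|_a\le2K\epsilon^2$ is preserved. It implies $\mu_*\|G\|_1\le\mu_*a^{-1}\|G\|_a\le2K\Lambda\epsilon\delta$.

**The bound $H$.** The same lemmas now give

$$
\|H'\|_1\le K(\epsilon+\mu_*\|H\|_1)(1+\|H\|_1),
$$

so $\|H\|_1\le2K\epsilon$ is preserved.

The iterates increase to a fixed point $(G,H)$ of (3.1), which satisfies

$$
\|G\|_a\le K\epsilon^2,\qquad\mu_*\|G\|_1\le K\epsilon\delta,\qquad\|H\|_1\le K\epsilon.\tag{3.2}
$$

Let $\bar f:=\sup_x\mathcal E+G+\mathcal M+H$. Since $\|\bar f\|_1<\infty$, the function $W:=\mu_*(Q^+(\bar f,\bar f)+\bar f\nu[\bar f])$ is integrable. Let $\mathcal K$ be the set of $(\phi,g,h)\in L^1(\partial\Omega)\times L^1(\Omega\times\mathbb R^3)^2$ such that

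$$
\begin{gathered}
\langle\phi\rangle=1,\qquad|\phi-1|\le\tfrac12,\qquad|v\cdot\nabla_xg|\le W,\qquad|v\cdot\nabla_xh|\le W,\\
0\le wg\le\mathcal E+G,\qquad0\le wh\le\mathcal M+H .
\end{gathered}
$$

This set is nonempty, convex and closed, and it has an integrable majorant. It is therefore compact and metrizable in the weak topology.

For an element of $\mathcal K$, define the density of slow particles and its optical depth by

$$
\varrho(x):=\mu\int g\,dv,\qquad\tau(x,\omega):=\int_0^s\varrho(x-t\omega)\,dt .
$$

Since $g\le2E+G$ and $h\le2M+H$, we have

$$
\Phi[f]+\int h\,dv+a\int g\,dv\lesssim1.\tag{3.3}
$$

Thus $\nu[f]=|v|\int g\,dv+O(1+|v|)$. Also $\tau\lesssim\mu[\mathcal E]_1+\mu\|G\|_1$. Consequently,

$$
0\le\tau\le K\epsilon,\qquad|A-\tau|\lesssim\mu(1+|v|^{-1}).\tag{3.4}
$$

**Lemma 3.2.** *For every $\lambda\in[0,\Lambda]$, the operator $\Psi_\lambda$ maps $\mathcal K$ into itself.*

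*Proof.* The bounds on $wg'$ and $wh'$ follow from (3.1). The bounds on the derivatives follow from

$$
v\cdot\nabla_xg'=\mu Q^+(g,g)-\mu\nu[f]g',\qquad v\cdot\nabla_xh'=\mu Q^+(2g+h,h)-\mu\nu[f]h'.\tag{3.5}
$$

Without collisions, the flux $J[g'+h']$ would equal $P\phi$. Attenuation changes it by at most $2P1_\Gamma\lesssim D^2$ on rays from $Z$, and by at most $2\int MA|v|\,dv\le K\epsilon$ on the other rays. The gain terms add at most $\|G\|_a+\|H\|_1$. Hence

$$
|J[g'+h']-P\phi|\le K\epsilon.\tag{3.6}
$$

By (2.3), $|\phi'-1|\le q/2+2K\epsilon\le1/2$. ∎

### 3.2 Existence theorem for a prescribed mass

We call a fixed point of $\Psi_\lambda$ in $\mathcal K$ a *state at $\lambda$*. Its *mass* is $\mathfrak m:=\mu\iint f$.

**Lemma 3.3.** *Every state satisfies*

$$
\phi=J[f],\qquad|\phi-1|\le K\epsilon,\qquad\nu[f]\ge\nu_0,
$$

*where $\nu_0>0$ depends only on $\Omega$. If $\lambda>0$, then $F=\mu f$ solves (1.1) with $m=\mathfrak m$, and $\langle J[F]\rangle=\mu$.*

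*Proof.* Adding the equations (3.5) gives $v\cdot\nabla_xf=\mu(Q^+(f,f)-f\nu[f])$, with incoming data $\phi M_T$. Both collision terms are integrable and have the same integral. Integration along chords gives $\langle J[f]\rangle=\langle\phi\rangle=1$. Hence $\phi=J[f]$ by (2.7). Then (3.6) and (2.3) give $|\phi-1|\le K\epsilon$.

Fix a closed ball inside $\Omega$. For any $x\in\Omega$, the directions whose backward ray meets this ball form a set of measure $\gtrsim1$, and on this set $s\gtrsim1$. By (2.1), those with $y_b\in\Gamma$ have measure $O(D^2)$. For the remaining directions and $1\le|v|\le2$, we have $h\ge\frac12Me^{-A}\gtrsim1$. Thus $h(x,\cdot)\gtrsim1$ on a set of measure $\gtrsim1$, which gives $\nu[f]\ge\nu_0$.

The bound $f\le Ce^{-|v|^2/4}$ is proved in Appendix C. ∎

**Theorem 3.4 (States of prescribed mass).** *Let $[\lambda',\lambda'']\subset[0,\Lambda]$ with $\lambda'<\lambda''$, and let $m>0$. Assume that every state at one endpoint has mass less than $m$, and every state at the other has mass greater than $m$. Then there is a state of mass $m$ at some $\lambda\in(\lambda',\lambda'')$.*

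*Proof.* On $[\lambda',\lambda'']\times\mathcal K$, consider the map

$$
(\lambda,\phi,g,h)\mapsto\Big(\operatorname{pr}\Big(\lambda\pm\Big(m-\mu\iint(g+h)\Big)\Big),\ \Psi_\lambda(\phi,g,h)\Big).
$$

Here $\operatorname{pr}$ is the projection onto $[\lambda',\lambda'']$. The sign is $+$ if the smaller masses occur at $\lambda'$, and $-$ otherwise. This map is weakly continuous by Appendix B, so it has a fixed point by the Schauder–Tychonoff theorem. The fixed point is a state. By the hypothesis and the choice of sign, its parameter is not an endpoint. Its mass therefore equals $m$. ∎

## 4. Two-sided bounds on the mass

Define

$$
m_*:=\tfrac14\epsilon|\Gamma|\asymp\delta^7,\qquad\Sigma(\lambda):=\sum_{j=1}^kb_j\min\{1,\lambda/\theta_j\}.
$$

**Theorem 4.1 (Mass of a state).** *There is $C_0\ge1$, depending only on $\Omega$, such that every state at $\lambda\in[1,\Lambda]$ satisfies*

$$
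C_0^{-1}\Sigma(\lambda)-C_0(1+\log\lambda)\ \le\ \frac{\mathfrak m-m_*}{\epsilon m_*}\ \le\ C_0(1+\Sigma(\lambda))-C_0^{-1}\log\lambda.\tag{4.1}
$$

**Remark 4.2.** The data affect how small $\delta$ must be, but they do not affect $C_0$. We may therefore choose them in terms of $C_0$.

For the rest of this section we fix a state at $\lambda\in[1,\Lambda]$. The thickness of the layer of slow particles is of order

$$
\ell:=a/\mu=D/\lambda .
$$

We also set

$$
V(x):=\int_{\mathbb S^2}\tau(x,\omega)\,d\omega=\int_\Omega\frac{\varrho(z)}{|x-z|^2}\,dz,\qquad Y:=\int_\Omega\varrho V\,dx .
$$

### 4.1 Bounds on the layer of slow particles

**Lemma 4.3.** *We have $\tau(y,\omega)\,\omega\cdot n(y)\lesssim\epsilon$ for almost every outgoing pair $(y,\omega)$. Moreover,*

$$
V\lesssim\epsilon(1+\log\lambda),\qquad Y\gtrsim\epsilon^2D^2\log\lambda .
$$

*Proof.* **The upper bounds.** By (2.7) and Lemma 3.3,

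$$
g\le2E\,e^{-\nu_0\mu d(x)/|v|}+G .
$$

Integrate in $v$ and use Lemma A.1(i) to replace $E$ by $\bar E$. The terms with $j\ge1$ contribute $O(\mu\epsilon_j/a_j)\le K\epsilon^2$ to $\varrho$. For $j=0$, substitute $|v|=ar$ and use

$$
\int_0^\infty e^{-r^2/2-\nu_0d/(\ell r)}r^2dr\lesssim(1+d/\ell)^{-2}.
$$

Together with (3.2), this gives

$$
\varrho\lesssim\varrho_0+K\epsilon\delta+o(1),\qquad\varrho_0:=\frac\epsilon\ell\,\zeta\,(1+d/\ell)^{-2}.\tag{4.2}
$$

The last two terms contribute $O(\epsilon)$ to $\tau$ and to $V$.

On a chord ending at $y$, (2.2) gives $d\gtrsim(\omega\cdot n)\min\{t,L-t\}$. The integral of $\varrho_0$ over the chord is thus $O(\epsilon/\omega\cdot n)$. This proves the first claim.

Each level set $\{d=t\}$ bounds a convex set, so its area in any ball of radius $r$ is at most $4\pi r^2$. Since $\zeta(z)\le\min\{1,D/|z-y_0|\}$, the integral of $\zeta$ over that part of the level set is $O(\min\{r^2,Dr\})$. The coarea formula and $\varrho_0\le\epsilon/\ell$ then give

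$$
\frac1{r^2}\int_{\Omega\cap B(x,r)}\varrho_0\lesssim\epsilon\min\{r/\ell,\ 1,\ D/r\}.
$$

Summing over dyadic $r$ proves the bound on $V$.

**The lower bound.** Let

$$
\mathcal L:=\{x\in\Omega:|x-y_0|<D/2,\ d(x)<\ell/4\}.
$$

Take $x\in\mathcal L$, and let $z$ be a boundary point nearest to $x$. If $\omega\cdot n(z)\le-1/2$, then convexity gives $s\le2d(x)<\ell/2\le D/2$, so $y_b\in\Gamma$. For these directions and $a/2\le|v|\le a$, (3.3) gives $A\lesssim\mu\ell/a=1$. Keeping only the particles emitted from $Z_0$ and using Lemma A.1(i), we find

$$
\varrho\gtrsim\epsilon/\ell-o(1)\quad\text{on }\mathcal L .
$$

In coordinates that flatten the boundary, $\mathcal L$ contains a box with sides comparable to $D$, $D$ and $\ell$. Hence

$$
\int_{\mathcal L}\int_{\mathcal L}\frac{dx\,dz}{|x-z|^2}\gtrsim\ell^2\int_{[0,D]^2}\int_{[0,D]^2}\frac{dx'\,dz'}{|x'-z'|^2+\ell^2}\gtrsim\ell^2D^2\log(1+\lambda).
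$$

For large $N$, this proves the bound on $Y$. ∎

### 4.2 The collision frequency due to the fast particles

Define the intensity $I(x,\omega):=\int_0^\infty h(x,r\omega)r^3dr$. Then

$$
\Phi[h]=\int I\,d\omega,\qquad J[h]=\int_{\omega\cdot n>0}I\,\omega\cdot n\,d\omega .
$$

**Lemma 4.4.** *There is $e(\omega)\ge0$ with $\int e\,d\omega\le K\epsilon\delta$ such that*

$$
|\pi I-\phi(y_b)-\tau|\le2\chi+e(\omega),\tag{4.3}
$$

*almost everywhere in $\Omega\times\mathbb S^2$ and on the outgoing boundary.*

*Proof.* Consider the first term of $h$ in (2.7). Where $\chi=0$, it contributes $\phi(y_b)-\tau$ to $\pi I$, with error at most $K\epsilon^2$. This follows from (3.4) and $|\phi-1|\le K\epsilon$. Where $\chi=1$, it vanishes and $|\phi(y_b)-\tau|\le2$.

We show that the second term, $\mu\mathcal T_fQ^+(2g+h,h)$, contributes $2\tau$. We modify it in four steps. Each error $U$ will satisfy $\int|v|\sup_x|U|\,dv\le K\epsilon\delta$, so its intensity can be included in $e$.

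1. Replace $\mathcal T_f$ by $\mathcal T$. The error is at most $AH$, which is acceptable by (3.2) and (3.4).

2. Drop $Q^+(h,h)$. By Lemma 2.1, the error has size $O(\mu)$.

3. Replace $Q^+(g,h)$ by $Q^+(g,M)$. By (2.7), (3.4) and Lemma 3.3,
   $$|h-M|\le\chi M+H_1(v),\qquad\|H_1\|_1\le K\epsilon .$$
   Since $g\le\mathcal E+G$, Lemmas 2.1 and 3.1 bound the size of the error by $K\epsilon^2+K\mu\|G\|_1\le K\epsilon\delta$.

4. Write $Q^+(g,M)=\int g(x,u)\kappa_u\,du$, where $\kappa_u$ is $Q^+$ applied to a unit mass at $u$ and to $M$. Replace $\kappa_u$ by $\kappa_0$. By (2.5),
   $$\kappa_0(v)=\frac{e^{-|v|^2/2}}{\pi|v|}\in W^{1,1}(\mathbb R^3).$$
   Translation invariance and (2.4) give
   $$\|\kappa_u(u+\cdot)-\kappa_0\|_{L^1}\le\int|v|\,|M(u+v)-M(v)|\,dv\lesssim|u| .$$
   Hence $\|\kappa_u-\kappa_0\|_{L^1}\lesssim|u|$. For $a^2\le T\le1$ we have $M_T(u)\lesssim(a+|u|)^{-4}e^{-|u|^2/4}$. The error therefore has size $O(\mu\int|u|\sup_xg\,du)=O(\mu\log(1/a))$.

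What remains is $2\tau(x,\hat v)\kappa_0(v)/|v|$. Its intensity is

$$
2\tau\int_0^\infty\kappa_0(r\omega)r^2dr=2\tau/\pi .\qquad∎
$$

**Corollary 4.5.** *We have*

$$
|\phi-1|\lesssim\epsilon,\qquad\Phi[g]\lesssim\epsilon+o(1),\qquad\Phi[h]=4+\frac V\pi+O(\epsilon)+o(1).
$$

*Proof.* We have $\phi=J[h]+J[g]$ and $J[g]\le2P1_\Gamma+\|G\|_a\le K\epsilon\delta$. Integrating (4.3) against $\omega\cdot n$ and using Lemma 4.3 gives $|\phi-P\phi|\lesssim\epsilon$. The first claim follows from (2.3).

By Lemma A.1(i), $\int\chi\,d\omega\lesssim\epsilon+o(1)$. Since $\Phi[g]\le\frac2\pi\int\chi\,d\omega+\|G\|_a$, this proves the second claim. Integrating (4.3) over $\mathbb S^2$ gives the third. ∎

### 4.3 The balance of slow particles

*Proof of Theorem 4.1.* Write $g=g_0+g_1$ for the two terms in (2.7), and put

$$
m_c:=\int\varrho\,dx,\qquad\Pi:=\mu\iint g_0\,\nu[f].
$$

The function $g_1\ge0$ has zero incoming data and source $\mu Q^+(g,g)$. Integration along chords and Corollary 4.5 give

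$$
0\le\mu\iint g_1\nu[f]\le\mu\iint Q^+(g,g)=\mu\iint g\,\nu[g]\le2\int\varrho\,\Phi[g]\lesssim\epsilon m_c+o(1).
$$

Since $g\nu[h]=g_0\nu[f]+g_1\nu[f]-g\nu[g]$, it follows that

$$
\mu\iint g\,\nu[h]=\Pi+O(\epsilon m_c)+o(1).
$$

By (3.3), $\nu[h]=\Phi[h]+O(|v|)$, so the left side equals $\int\varrho\,\Phi[h]+O(\mu)$. Corollary 4.5 now yields

$$
4m_c+\frac Y\pi=\Pi+O(\epsilon m_c+\mu)+o(1).\tag{4.4}
$$

It remains to evaluate $\Pi$. Integration along chords gives

$$
\Pi=\int_Z\phi(y)\beta(y)\,dS,\qquad\beta(y):=\int_{v\cdot n<0}M_{T(y)}(v)\,|v\cdot n|\,(1-e^{-A^*})\,dv\in[0,1].
$$

Here $A^*$ is the value of $A$ at the far end of the chord issued from $(y,v)$. By (2.2), Lemma 3.3 and (3.4),

$$
\frac{\mu|\hat v\cdot n|}{|v|}\lesssim A^*\lesssim K\epsilon+\frac\mu{|v|}.
$$

On $Z_j$, substitute $|v|=a_jr$ and use (2.6). On $Z_0$ this gives $1-\beta\lesssim\ell^2\le D^2\le\epsilon$. On $Z_j$ with $j\ge1$ it gives

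$$
\min\{1,\lambda/\theta_j\}\lesssim\beta\lesssim\min\{1,\lambda/\theta_j\}+K\epsilon .
$$

Since $|Z_j|=\epsilon_j|\Gamma|$ and $\phi=1+O(\epsilon)$, we obtain for large $N$

$$
\Pi=4m_*\big(1+\epsilon\Sigma'+O(\epsilon)\big),\qquad\text{where }\Sigma'\asymp\Sigma(\lambda).\tag{4.5}
$$

For small $\delta$ we have $\mu\le\epsilon m_*$, because $\epsilon m_*\asymp\delta^{10}$. As $Y\ge0$, (4.4) and (4.5) imply $m_c\le2m_*$. Lemma 4.3 then gives

$$
\epsilon m_*\log\lambda\lesssim Y\lesssim\epsilon m_*(1+\log\lambda).
$$

Finally, $\mathfrak m=m_c+O(\mu)$ by (3.3). Hence

$$
\frac{\mathfrak m-m_*}{\epsilon m_*}=\Sigma'-\frac Y{4\pi\epsilon m_*}+O(1),
$$

which proves (4.1). ∎

## 5. Application to the uniqueness problem

**Theorem 5.1 (Non-uniqueness of the steady state).** *Let $\Omega\subset\mathbb R^3$ be a bounded convex domain with smooth boundary and positive principal curvatures. Let $k\in\mathbb N$ and $\eta>0$. There are a function $T\in C^\infty(\partial\Omega;(0,1])$, equal to $1$ outside a set of diameter less than $\eta$, and a nonempty open interval of masses $m$ contained in $(0,\eta)$, for which (1.1) has at least $k$ distinct solutions.*

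*Proof.* Let $C_0$ be the constant of Theorem 4.1, and put $\theta_0:=1$. For $j=1,\dots,k$ in turn, first choose $\lambda_j>\theta_{j-1}$ such that

$$
C_0^{-1}\log\lambda_j\ge1+C_0\Big(2+\sum_{i<j}b_i\Big).
$$

Then put $\theta_j:=2^jb_j\lambda_j$, where $b_j\ge1$ is so large that

$$
C_0^{-1}b_j\ge1+C_0(1+\log\theta_j).
$$

This is possible because the right side grows only logarithmically in $b_j$. Set $\Lambda:=\theta_k$. Take $\delta$ small and $N$ large, so that the preceding results hold and $2D,2m_*<\eta$.

For $i\ge j$ we have $b_i\lambda_j/\theta_i\le2^{-i}$. Therefore

$$
\Sigma(\lambda_j)\le1+\sum_{i<j}b_i,\qquad\Sigma(\theta_j)\ge b_j .
$$

By (4.1), every state at $\lambda_j$ has mass at most $m_*(1-\epsilon)$, and every state at $\theta_j$ has mass at least $m_*(1+\epsilon)$.

Let $|m-m_*|<\epsilon m_*$. Theorem 3.4 gives a state of mass $m$ in each of the $k$ disjoint intervals $(\lambda_j,\theta_j)$. By Lemma 3.3, these states give solutions of (1.1) with the same $T$ and $m$. Their mean wall fluxes $\mu=\lambda\delta^{12}$ differ, so the solutions are distinct. ∎

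**Remark 5.2.** Each of these solutions also solves the time-dependent Boltzmann equation. For this wall temperature, no steady state attracts all bounded initial data of mass $m$ with Gaussian tails.

## Conclusion

We have shown that wall temperature alone can produce any finite number of steady states of equal mass, in every smooth uniformly convex container. In particular, the uniqueness known for nearly isothermal walls does not extend to arbitrary smooth wall temperatures.

Several questions remain. First, our examples have the very large temperature ratio $\delta^{-28}$, and we do not know how small a ratio permits non-uniqueness. Second, we have not determined which of the states are dynamically stable. Finally, the proof uses the hard-sphere kernel, and other interactions would require a new computation of the balance (4.4).

## Appendix A. Averaging over the cold spots

**Lemma A.1.** *Let $0\le z_N\le1$ converge weakly-$*$ to $z$ in $L^\infty(\partial\Omega)$. Let $\xi(v)$ be continuous, with $0\le\xi\le Ce^{-|v|^2/4}$. Put $U_N:=z_N(y_b)\xi$ and $U:=z(y_b)\xi$, and let $U_N',U'$ be a second family of this kind. Then the following hold.*

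*(i) $\int(z_N-z)(y_b(x,\omega))\,\psi(\omega)\,d\omega\to0$, uniformly for $x$ in compact subsets of $\Omega$ and $\psi$ in compact subsets of $L^1(\mathbb S^2)$.*

*(ii) $\limsup_N[U_N]_\alpha\le[U]_\alpha$ for every $\alpha>0$.*

*(iii) $\|\mathcal TQ^+(U_N,U_N')-\mathcal TQ^+(U,U')\|_\alpha\to0$ for every $\alpha>0$.*

*Proof.* For continuous $\psi$, the change of variables (2.1) produces a compact family of test functions on $\partial\Omega$ as $x$ ranges over a compact set. This gives (i) for such $\psi$. The general case follows by approximation.

Fix $p\ne0$. In the parametrization used in Lemma 3.1,

$$
\mathcal RU_N(x,\omega,p)=\frac1{|p|}\int_{r>0}z_N(y_b(x,\sigma))\,\xi(r\sigma)\,r^3\,d\sigma,\qquad r=\frac p{\sigma\cdot\omega}.
$$

The test function depends continuously on $\omega$ in $L^1(\mathbb S^2)$. By (i), $\mathcal RU_N\to\mathcal RU$ uniformly in $\omega$ and locally uniformly in $x$. These functions are bounded by $C'e^{-p^2/4}$, so their chord integrals converge uniformly by (2.2). Dominated convergence in $p$ gives (ii).

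For (iii), fix $v\ne0$ and use (2.5). For almost every $u$ we have $v\cdot\omega\neq0$. The factor $\mathcal RU_N'$ may therefore be replaced by $\mathcal RU'$, by dominated convergence. The limit $\mathcal RU'$ is bounded, and it is continuous in $x$ by (2.1). Hence (i) allows us to replace $U_N$ by $U$. Thus $Q^+(U_N,U_N')\to Q^+(U,U')$ locally uniformly in $x$. These functions are bounded by $C'(1+|v|)e^{-|v|^2/4}$, so (2.2) and dominated convergence in $v$ give (iii). ∎

## Appendix B. Weak continuity of the operator

We follow the stability argument of DiPerna and Lions [8]. It uses the $L^1$ averaging lemma of [12] in the following form. Suppose that $u_i$ and $v\cdot\nabla_xu_i$ have a common majorant in $L^1(\Omega\times\mathbb R^3)$, and that $u_i\rightharpoonup u$. Then $\int u_i\psi\,dv\to\int u\psi\,dv$ in $L^1(\Omega)$ for every bounded $\psi(v)$. For elements of $\mathcal K$, this extends to $|\psi|\le C(1+|v|)$, because $\|\bar f\|_1<\infty$.

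Let $(\lambda_i,\phi_i,g_i,h_i)$ converge weakly in $[0,\Lambda]\times\mathcal K$. Then $\nu[f_i](\cdot,v)\to\nu[f](\cdot,v)$ in $L^1(\Omega)$ for each $v$. The exponential factors in (2.7) therefore converge in measure, both in the interior and on the outgoing boundary.

For bounded $\varphi(x)$ and $\psi(v)$, (2.4) gives

$$
\iint\varphi\psi\,Q^+(g_i,h_i)=\iint\varphi(x)g_i(x,u)\Big(\int h_i(x,u_*)|u-u_*|\psi_{u,u_*}\,du_*\Big)du\,dx .
$$

The inner integral is bounded by $C(1+|u|)$ and converges in $L^1(\Omega)$ for each $u$. We may thus pass to the limit. The same argument applies to $Q^+(g_i,g_i)$ and $Q^+(h_i,h_i)$. All three are dominated by $Q^+(\bar f,\bar f)$, which is integrable against $1+|v|^{-1}$ by the proof of Lemma 2.1. They therefore converge weakly in $L^1$, also after division by $|v|$.

Now test any line of (2.7) against a bounded function. Each term is the integral of a dominated, weakly convergent sequence times a bounded sequence that converges in measure. Hence $\Psi_{\lambda_i}(\phi_i,g_i,h_i)\rightharpoonup\Psi_\lambda(\phi,g,h)$. The mass converges as well. Since $\mathcal K$ is metrizable, this proves the continuity used in Theorem 3.4.

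## Appendix C. The Gaussian bound

We use Carleman's method of plane integrals [4]. Let $f$ be a state and put $f_*:=w\sup_xf$, so that $f_*\le\bar f\in L^1$. Since $\nu[f]\ge\nu_0$, we have $\mu\mathcal T_f1\le1/\nu_0$. Thus (2.7) gives

$$
f_*\le2a^{-4}e^{-|v|^2/4}+\nu_0^{-1}Q^+(f_*,f_*).\tag{C.1}
$$

The projection onto a line of the uniform probability measure on a sphere has density at most the inverse of the diameter. By (2.4), $\mathcal RQ^+(f_*,f_*)\le\|f_*\|_{L^1}^2$ almost everywhere. Hence (C.1) gives $\mathcal Rf_*\le C$ almost everywhere, for some finite $C$. For almost every $v$,

$$
\int\frac{f_*(u)}{|u-v|}\,du=\frac1{2\pi}\int_{\mathbb S^2}\mathcal Rf_*(\omega,v\cdot\omega)\,d\omega\le2C .
$$

By (2.5), $Q^+(f_*,f_*)\le2C^2/\pi$. So $f_*$ is bounded by (C.1), as required.

## References

1. L. Arkeryd, R. Esposito, R. Marra and A. Nouri, Stability for Rayleigh–Bénard convective solutions of the Boltzmann equation, *Arch. Ration. Mech. Anal.* 198 (2010).
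2. L. Arkeryd and A. Nouri, $L^1$ solutions to the stationary Boltzmann equation in a slab, *Ann. Fac. Sci. Toulouse Math.* 9 (2000).
3. L. Arkeryd and A. Nouri, The stationary nonlinear Boltzmann equation in a Couette setting with multiple, isolated $L^q$-solutions and hydrodynamic limits, *J. Stat. Phys.* 118 (2005).
4. T. Carleman, *Problèmes mathématiques dans la théorie cinétique des gaz*, Almqvist & Wiksell, 1957.
5. E. Carlen, R. Esposito, J. Lebowitz, R. Marra and C. Mouhot, Uniqueness of the non-equilibrium steady state for a 1d BGK model in kinetic theory, arXiv:1904.05142.
6. C. Cercignani, *The Boltzmann Equation and Its Applications*, Springer, 1988.
7. H. Chen and C. Kim, Regularity of stationary Boltzmann equation in convex domains, arXiv:2006.09279.
8. R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989).
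9. R. Duan, F. Huang, Y. Wang and Z. Zhang, Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas, arXiv:1807.05700.
10. R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, *Comm. Math. Phys.* 323 (2013).
11. J. Evans and A. Menegaki, Existence of a non-equilibrium steady state for the non-linear BGK equation on an interval, arXiv:2007.15387.
12. F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988).
13. J.-P. Guiraud, Problème aux limites intérieur pour l'équation de Boltzmann en régime stationnaire, faiblement non linéaire, *J. Mécanique* 11 (1972).
14. R. Illner and M. Shinbrot, The Boltzmann equation: global existence for a rare gas in an infinite vacuum, *Comm. Math. Phys.* 95 (1984).
15. H.-W. Kuo, Equilibrating effect of Maxwell-type boundary condition in highly rarefied gas, arXiv:1505.02071.
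16. R. Medina, The Boltzmann equation with non-isothermal Maxwell boundary conditions, arXiv:2604.13572.
17. OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint, 2026, github.com/openai/math.
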